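\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{The Molecular Realizability of Weak Solutions\\ of the Euler Equations at Positive Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We ask which weak solutions of the compressible Euler equations are compatible with the mechanics of molecules. The molecules are identical elastic spheres in $\R^3$, with no noise, forces or walls, and their diameter tends to zero at a \emph{fixed positive} volume fraction. We prove that every bounded weak solution with density and temperature bounded away from zero is a limit of exact motions of this system, provided the volume fraction is below a threshold that depends only on the range of the solution. The pressure may be the true equilibrium pressure of hard spheres. Density and momentum are also realized for every bounded weak solution of the barotropic equations away from vacuum. In particular, the two shock solution of the Riemann problem and all its convex integration competitors are limits of Newtonian motions. Hence no criterion that rejects any of them follows from molecular mechanics alone. The initial configurations are specially prepared.
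\end{abstract}

\section*{Introduction}

In stating his sixth problem \cite{Hilbert}, Hilbert observed that Boltzmann's work ``suggests the problem of developing mathematically the limiting processes, there merely indicated, which lead from the atomistic view to the laws of motion of continua.''

For conservation laws this suggests a test that comes before any admissibility criterion. Call a weak solution \emph{realizable} if some sequence of exact motions of molecules converges to it. A solution that is not realizable may be discarded without further discussion. Molecular motions are determined by their initial data and make the classical action stationary, so one might hope that the test removes the irregular solutions of the Euler equations. The purpose of this paper is to show that it removes none of them.

The need for a test arises from the work of De Lellis and Sz\'ekelyhidi \cite{DS}, who found infinitely many entropic solutions with the same data. This happens even for the Riemann problem \cite{CDK}. Chiodaroli and Kreml \cite{CK} showed that the entropy rate criterion of Dafermos \cite{Daf} can reject the classical two shock solution. Gimperlein, Grinfeld, Knops and Slemrod \cite{GGKS} then proposed the least action admissibility principle, which prefers the two shock solution in those examples. Markfelder and Pellhammer \cite{MP1,MP2} have since shown that this principle and its local version \cite{GGKS2} can also reject it. These criteria compare macroscopic solutions with one another. They leave open whether a gas of molecules can perform the rejected motions.

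The passage from particles to the Euler equations at fixed density was formulated by Morrey \cite{Morrey}. Olla, Varadhan and Yau \cite{OVY} justified it for smooth solutions after adding noise and modifying the kinetic energy. For deterministic hard spheres, Deng, Hani and Ma \cite{DHM} obtain smooth solutions from random initial data when the volume fraction tends to zero. The case of positive volume fraction, where the pressure is no longer that of an ideal gas, is discussed as an open problem in \cite{BGSS,PS}. Closest to our question is the paper of Dostoglou and Xue \cite{DX}, who exhibit particular non-unique macroscopic flows as limits of Hamiltonian dynamics. We know of no earlier result that realizes a general solution, even a smooth one, by three-dimensional hard spheres at positive volume fraction.

Our theorems assert that suitable initial configurations exist. These are highly ordered and are not in local thermal equilibrium, and we make no claim about configurations drawn from a local Gibbs distribution. The conclusion is that a molecular justification of any selection criterion must use a hypothesis on the microscopic initial state. Newton's laws and the macroscopic initial data do not suffice.

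The difficulty at positive density is that the mean free path is comparable to the diameter. Almost every line is blocked, and one stray sphere can destroy any order. We place the spheres in disjoint periodic tubes, as in the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaSz}, and use exactly timed collisions, as in the billiard ball computer of Fredkin and Toffoli \cite{FT}, though without mirrors. The main new ingredients are a collision of six spheres that can be repeated at full density, and a switch by which a vanishing fraction of the spheres decides where and when the others collide.

There are five sections. Section 1 states the results. Section 2 constructs the collisions of six spheres, which we call reactions. Section 3 shows that hard spheres at positive density can imitate exactly any history of a certain lattice gas. Section 4 steers this lattice gas along a prescribed macroscopic flow. Section 5 completes the proofs.

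\section{Hard spheres and the Euler system}

A \emph{motion} of diameter $\eps$ is a finite family of continuous, piecewise affine curves $x_i:\R\to\R^3$ with $|x_i-x_j|\ge\eps$ for $i\ne j$. The velocities $v_i=\dot x_i$ change only at contacts, by the elastic law
\[
v_i'=v_i-((v_i-v_j)\cdot a)a,\qquad v_j'=v_j+((v_i-v_j)\cdot a)a,\qquad a=(x_i-x_j)/\eps .
\]
We require that there be finitely many contacts, that none be grazing, and that no sphere take part in two at once. A motion is thus the unique solution of the hard sphere dynamics with its initial data.

Fix $\phi>0$, give each sphere the mass $\eps^3/\phi$, and form the densities of mass, momentum and energy,
\[
U^\eps(t)=(\rho^\eps,m^\eps,E^\eps)(t)=\frac{\eps^3}{\phi}\sum_i\big(1,v_i(t),\tfrac12|v_i(t)|^2\big)\,\delta_{x_i(t)} .
\]
A field $U=(\rho,m,E)$ on $[0,T)\times\R^3$, $T\le\infty$, is \emph{realizable at density $\phi$} if there are motions, one for each small $\eps$, such that
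\begin{equation}\label{conv}
\langle U^\eps(t),\psi\rangle\to\int U(t,x)\psi(x)\,dx\quad\hbox{locally uniformly in }t\in[0,T)
\end{equation}
for every $\psi\in C_c^\infty(\R^3)$. The spheres then fill the fraction $\pi\phi\rho/6$ of the volume. Note that \eqref{conv} includes the initial data. Countably many $\psi$ suffice, because $\rho^\eps,E^\eps\ge0$ and $|m^\eps|\le\rho^\eps+E^\eps$. By a diagonal argument, a limit of realizable fields in the sense of \eqref{conv} is realizable.

The Euler system of the gas is
\begin{equation}\label{euler}
\begin{gathered}
\partial_t\rho+\dv(\rho u)=0,\qquad \partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\qquad \partial_tE+\dv((E+p)u)=0,\\
E=\tfrac12\rho|u|^2+\tfrac32\rho\theta,\qquad p=\rho\theta\,Z(\phi\rho).
\end{gathered}
\end{equation}
Here $Z$ is a fixed continuous function with $1\le Z(s)\le 1+Cs$ for small $s$. This includes the ideal gas, $Z=1$, and the equilibrium law of hard spheres, $Z(s)=1+\frac{2\pi}{3}s+O(s^2)$ \cite{LP}. Weak solutions are solutions in the sense of distributions. We always use the representative of the conserved densities that is weakly continuous on $[0,T)$.

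\begin{theo}\label{main}
For every $A\ge1$ there is $\phi_0>0$ with the following property. If $0<\phi\le\phi_0$, then every weak solution of \eqref{euler} on $(0,T)\times\R^3$, $T\le\infty$, with $A^{-1}\le\rho,\theta\le A$ and $|u|\le A$ is realizable at density $\phi$.
\end{theo}

The threshold does not depend on $T$ or on the regularity of the solution, and no entropy inequality is assumed. The barotropic equations involve only mass and momentum, and for them we have the following result.

\begin{theo}\label{baro}
For every $A\ge1$ there is $\phi_0>0$ with the following property. Let $p$ be any continuous function and let $(\rho,m)$ be a bounded weak solution of
\[
\partial_t\rho+\dv m=0,\qquad \partial_tm+\dv(m\otimes m/\rho)+\nabla p(\rho)=0
\]
on $(0,T)\times\R^3$, with $A^{-1}\le\rho\le A$. Then there is a constant $E$ such that $(\rho,m,E)$ is realizable at every density $\phi\le\phi_0$.
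\end{theo}

Planar flows are included as flows independent of $x_3$. Thus Theorem~\ref{baro} applies to the two shock solution and to every convex integration solution compared with it in \cite{CK,GGKS,MP1,MP2}.

Both theorems follow from a statement about the balance laws
\begin{equation}\label{bal}
\partial_t\rho+\dv m=0,\qquad\partial_tm+\dv\Pi=0,\qquad\partial_tE+\dv q=0,\qquad \Pi=\Pi^T .
\end{equation}
Every motion satisfies such laws, and its stress is the kinetic stress plus a positive semidefinite collisional part; see Serre \cite{Serre}. So the fluxes produced by hard spheres obey $\Pi\ge m\otimes m/\rho$ and $\tr\Pi\ge2E$. The next result is a converse when the first inequality is strict and the collisional part is small.

\begin{theo}\label{hp}
For every $A\ge1$ there are $\phi_0,\beta_0>0$ with the following property. Let $(\rho,m,E,\Pi,q)$ be a weak solution of \eqref{bal} on $(0,T)\times\R^3$ with
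\begin{equation}\label{range}
A^{-1}\le\rho\le A,\quad |m|+|\Pi|+|q|\le A,\quad \Pi-\frac{m\otimes m}{\rho}\ge A^{-1}I,\quad 0\le\tr\Pi-2E\le\beta_0 .
\end{equation}
Then $(\rho,m,E)$ is realizable at every density $\phi\le\phi_0$.
\end{theo}

\section{Reactions}

Write $x=(x_1,x_\perp)\in\R\times\R^2$. A uniform motion with velocity $v$, $v_1\ne0$, has the form
\begin{equation}\label{leg}
x=(t-z_0)v+(0,z_\perp).
\end{equation}
We call $z=(z_0,z_\perp)$ its \emph{coordinates} and the full line $\R v+(0,z_\perp)$ its \emph{path}. The \emph{legs} of a motion are the half-infinite flights before the first and after the last collision of each sphere. A leg is on the right or on the left according as $x_1$ tends to $+\infty$ or $-\infty$ along it.

A \emph{reaction} $\gamma$ is a motion of six spheres of unit diameter such that
\begin{enumerate}
\item[(i)] the twelve legs have distinct rational velocities with $v_1\neq0$, and rational coordinates;
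\item[(ii)] any two legs on the same side have skew paths, more than $1$ apart.
\end{enumerate}
Property (ii) will allow us to repeat the reaction periodically in $t$ and $x_\perp$. Let $\nu_\gamma(v)$ be $1$ at the outgoing velocities, $-1$ at the incoming ones, and $0$ elsewhere. The map $(t,x)\mapsto(-t,-x)$ produces the \emph{reverse} reaction, for which $\nu_\gamma$ changes sign.

\begin{prop}\label{span}
Let $S$ be a finitely supported real function on $\{v\in\Q^3:v_1>0\}$ with $\sum_vS(v)(1,v,|v|^2)=0$. Then $S$, extended by zero, is a finite linear combination of the functions $\nu_\gamma$.
\end{prop}

For a unit vector $a$ put $R_aw=w-2(w\cdot a)a$. A collision with normal $\pm a$ takes the pair of velocities $V\pm w$ to $V\pm R_aw$. Rational unit vectors are dense in the unit sphere, so the corresponding $R_aw$ are dense in the sphere of radius $|w|$. We say that a pair \emph{straddles} if its first components have strictly opposite signs.

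\begin{lemma}\label{hex}
Let $V,w\in\Q^3$ and let $a$ be a rational unit vector with $R_aw\ne\pm w$. If $V\pm w$ and $V\pm R_aw$ both straddle, there are two reactions with the same leg velocities, except that the incoming pair $V\pm w$ of one is replaced by $V\pm R_aw$ in the other.
\end{lemma}

\begin{proof}
We first construct a motion of points and then thicken it; compare \cite{FKM}.

Complete $a$ to a rational orthonormal basis $a,b,c$. This can be done in infinitely many ways, since a rational orthogonal map takes $e_1$ to $a$. Put $g=R_cw$, so that $R_bg=-R_aw$. Each of the two given pairs is therefore taken to $V\pm g$ by a collision with rational normal. As $w$ is not parallel to $a$, there are infinitely many possible $g$. A line meets a sphere at most twice, so we may assume that $V\pm g$ lie on none of the four lines $\R(V\pm w)$, $\R(V\pm R_aw)$.

Let $A_1=0$, $B_2=V+g$, $B_3=V-g$. Choose rational points $A_2,A_3,B_1$ with first components in $(-1,1)$, very far from each other and from the first three. For $i\ne j$, join the event $(0,A_i)$ to the event $(1,B_j)$ by an edge of velocity $u_{ij}=B_j-A_i$. The six edges form a hexagon. For a generic choice, the three new points avoid the four lines, the vectors $(1,u_{ij})$ span $\R^4$, and no $A_i-A_k$ is parallel to any $B_j-B_l$ ($i\ne k$, $j\ne l$). By the last property, edges meet only at common ends.

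At $A_1$ attach either given pair as incoming legs. At each other vertex, consider the sphere in velocity space that has the two edge velocities as a diameter. Its radius is large and the first component of its centre is bounded, so its straddling diameters form a nonempty open set. Treat the five vertices in turn. At each, choose a straddling diameter related to the edge pair by a rational unit normal. Require that the two lines through the vertex in these directions miss the other five points and be skew to all lines chosen at earlier vertices, including the four at $A_1$. This excludes only finitely many circles and points of the sphere. Attach the chosen pair as incoming legs at $A_i$, or as outgoing legs at $B_j$. No leg has the velocity of an adjacent edge, since its line misses the other vertices.

To give the spheres unit diameter, place the two centres at each vertex a unit normal apart, with the sign for which they approach before the collision. Keep all velocities, and let the edges have unknown durations $T_{ij}$. The only condition is that the hexagon close, and it reads
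\[
\sum\pm T_{ij}(1,u_{ij})=\hbox{a given vector of }\Q^4 ,
\]
with signs alternating around the hexagon. There is a rational solution because the $(1,u_{ij})$ span $\R^4$. Since $\sum\pm(1,u_{ij})=0$, we may add a large integer $N$ to every $T_{ij}$. The result lies within $O(1)$ of the point motion dilated by $N$. Spheres on flights with a common vertex touch only there. Spheres on other simultaneous flights stay far apart. We have obtained a motion satisfying (i). Two legs at the same vertex are on opposite sides, and legs at different vertices have skew paths at a distance of order $N$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{span}]
Let $\psi:\Q^3\to\R$ annihilate every $\nu_\gamma$. By linear algebra it suffices to show that on $\{v_1>0\}$ the function $\psi$ is a combination of $1,v,|v|^2$.

Take a rational unit vector $a\ne\pm e_1$ and rational points $v$, $v+la$ in this half space. Choose a rational $v_*$ with $v_*\cdot a=v\cdot a+l$ and with very negative first component. The collision with normal $a$ takes $(v,v_*)$ to $(v+la,v_*-la)$, and both pairs straddle. By Lemma~\ref{hex}, or trivially if the pairs coincide,
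\[
\psi(v+la)-\psi(v)=\psi(v_*)-\psi(v_*-la).
\]
So the left side depends on $v$ only through $v\cdot a$. The choices $a=e_2,e_3$ give $\psi=\psi_1(v_1)+\psi_2(v_2)+\psi_3(v_3)$. Write $\Delta_x$ for the difference with step $x$. The choice $a=(3,4,0)/5$ gives, for positive rational $l,l'$,
\[
\Delta_{3l}\Delta_{4l'}\psi_1(v_1)+\Delta_{4l}\Delta_{-3l'}\psi_2(v_2)=0 .
\]
Thus $\Delta_x\Delta_y\psi_1$ does not depend on the base point. It is then additive in $x$ and in $y$, and so equals $2cxy$ for some $c$. It follows that $\psi_1-cv_1^2$ and $\psi_2-cv_2^2$ have vanishing second differences, and hence are affine on the rationals. The choice $a=(3,0,4)/5$ gives the same for $\psi_3-cv_3^2$.
\end{proof}

\section{A lattice gas made of hard spheres}

Fix a finite set $\Gamma$ of reactions and a finite set $\V\subset\{v\in\Z^3:v_1\ne0\}$. Suppose that $\V$ contains all the leg velocities and two velocities $v^\pm=c_\pm e_1$ with $c_+>c_-$. Let $D$ be a common denominator of the coordinates of the legs. A \emph{label} is an element
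\[
\lambda=(\lambda_0,\lambda_\perp)\in D^{-1}\Z\times(D^{-1}\Z/\Z)^2 .
\]
Its \emph{class} is $\lambda_\perp$, which we represent in $[0,1)^2$. There are $D^2$ classes. The coordinates of the leg of $\gamma$ with velocity $v$ define a label $\lambda^{\gamma,v}$.

A \emph{history} consists of finitely many labelled \emph{particles}. At integer times they occupy distinct \emph{slots} $(k,v)\in\Z^3\times\V$. They fly freely, from $(k,v)$ to $(k+v,v)$ in unit time, except for finitely many interventions of two kinds. The integer $K$ below will be fixed in Proposition~\ref{sim}.

\begin{enumerate}
\item[(R)] The \emph{reaction} $(\gamma,\lambda)$ is possible at a site $k$ and an integer time if each incoming slot $(k,v)$ holds the label $\lambda+\lambda^{\gamma,v}$ and each outgoing slot is empty. It empties the incoming slots and fills the outgoing ones with the labels $\lambda+\lambda^{\gamma,v}$. At most one reaction occurs at a given site and time.
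\item[(P)] A \emph{push} of length $h\in\mathbb N$ over an integer interval $[n,n']$ involves $Kh$ particles of velocity $v^+$ and $Kh$ of velocity $v^-$, all of one class and on one line $k+\Z e_1$. At time $n$ the first group is strictly to the left of the second, and free flight would put it strictly to the right at time $n'-1$. The particles leave the lattice and reappear at time $n'$ in their free flight slots displaced by $\pm he_1$. Pushes of disjoint sets of particles may share the same $h$ and $[n,n']$, and no other intervention occurs in that interval. These pushes must be coloured with $20$ colours so that, for any two with the same colour, class and line, the convex hulls of the free flight positions stay more than $2h+2$ apart.
\end{enumerate}

Reactions will redistribute velocities, and pushes will supply the collisional pressure. In a head-on collision two spheres exchange velocities. We agree to exchange their names as well, so that each keeps its velocity and jumps by $\eps$.

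\begin{prop}\label{sim}
There are $K\in\mathbb N$ and $b,H_0>0$, depending only on $\Gamma$ and $\V$, with the following property. Take any history and any $H\ge H_0$. For a sufficiently large integer $N_1$ put
\[
\eps=\frac1{KN_1},\qquad N_2=\Big\lfloor\frac{b}{H\eps}\Big\rfloor .
\]
Then there is a motion of diameter $\eps$, with speeds bounded in terms of $\Gamma$ and $\V$, consisting of $O(\eps^{-2})$ auxiliary spheres and a block of $N_1N_2^2$ spheres for each particle. The spheres of a block have the velocity of their particle and lie within distance $1$ of it, with two exceptions. Within time $1/2$ of a reaction, the spheres of the six incoming blocks collide among themselves and form the outgoing blocks. During a push, the spheres lie within $h+1$ of the free flight position.
\end{prop}

We use the familiar solution of the hard rod system \cite{BDS}. Suppose that, in some Galilean frame, two trains of spheres approach each other on a line, each with a single velocity and positive gaps. Deleting the lengths of the rods turns them into free points. Hence:
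\begin{quote}
$(*)$ The trains pass through each other by binary head-on collisions, no later than free points with the same initial positions would. Each sphere is displaced, in the direction of its velocity relative to the other train, by $\eps$ times the number of spheres in that train.
\end{quote}

\begin{proof}[Proof of Proposition~\ref{sim}]
Constants $C$ depend only on $\Gamma$ and $\V$.

\medskip\noindent\emph{Step 1: tracks.} The \emph{main tracks} are the world lines $k+tv$, with $k\in\Z^3$, $v\in\V$. There is an integer $G\ge2$ such that two of them can meet only at times in $G^{-1}\Z$.

For each $v\in\V$ and $e\in\{\pm e_2,\pm e_3\}$ introduce two \emph{stations} $(v,e,s)$, one with $s\in(-1/G,0)$ and one with $s\in(0,1/G)$. Let $e'$ be whichever of $e_2,e_3$ is orthogonal to $e$. Give each station two more numbers $s^-<s<s^+$ in the same interval. Take all these numbers, together with $1$, rationally independent. The station has the \emph{trigger tracks} and \emph{key tracks}
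\[
k+tv+(t-s)e,\qquad k+tv+(t-s)e+(t-s^\pm)e',\qquad k\in\Z^3 .
\]

Each track has the form $k+tu-o$, with $u\in\Z^3$ and $o$ equal to $0$, $se$ or $se+s^\pm e'$. Suppose two distinct tracks meet, so that $u\ne\tilde u$ and $o-\tilde o\in\R(u-\tilde u)+\Z^3$. Take the scalar product with the integer vectors orthogonal to $u-\tilde u$. By rational independence, the vector coefficient of each station number in $o-\tilde o$ is parallel to $u-\tilde u$. Therefore:
\begin{enumerate}
\item[(T1)] A key track meets only trigger tracks of its own station, at times in $s^\pm+\Z$.
\item[(T2)] Otherwise a trigger track meets only main tracks, or trigger tracks with the same $e'$, and the relative velocity is parallel to $e$.
\end{enumerate}
In (T2), if the relative velocity is $le$, the meeting times satisfy $lt\equiv s-\tilde o\cdot e \pmod 1$. A time in $s+\Z$ occurs only when $l=1$ and $\tilde o=0$. Choosing $s^\pm$ close to $s$, we obtain:
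\begin{enumerate}
\item[(T3)] During $[n+s^-,n+s^+]$, $n\in\Z$, a trigger track meets only key tracks and one main track. The latter has velocity $v$ and is met at time $n+s$.
\end{enumerate}
The same scalar product argument, applied to the transverse components alone, gives:
\begin{enumerate}
\item[(T4)] A key track never crosses a spatial line $k+\R e_1$, $k\in\Z^3$. A trigger track can do so only if $v\cdot e'=0$.
\end{enumerate}

Except in the middle of a push, every sphere will stay within $Cb$ of a track. The tracks form finitely many $\Z^4$-periodic families with integer velocities. We may therefore fix $b$ so small that spheres on different tracks can touch only in small, disjoint neighbourhoods of the events at which the tracks meet. Likewise, a sphere within $Cb$ of a line $k+\R e_1$ can be touched only by spheres whose track meets that line.

\medskip\noindent\emph{Step 2: blocks and lanes.} Let $M$ be a large constant and fix an integer $K\ge M/b$. The block on the track $k+tv$ with coordinates $z$ consists of the spheres with centres
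\begin{equation}\label{block}
X_i(t)+\eps(0,z_\perp+Hj),\qquad X_i(t)=k+\big(t-\eps(z_0+iM)\big)v,
\end{equation}
for $1\le i\le N_1$ and $j\in\{1,\dots,N_2\}^2$. Those with the same $i$ form a \emph{slice}. For small $\eps$ the block lies within $Cb$ of its track. A particle with label $\lambda$ is represented by a block with $z_0=\lambda_0$ and $z_\perp\in\lambda_\perp+\Z^2$.

Choose $R$ to exceed by $2$ all the $|z_\perp|$ of the legs in $\Gamma$, and all values of $|x_\perp|$ on the flights between collisions. For $Y\in\Z^2$, define \emph{lane} $p$ to be the square $pY+[-R,R]^2$. Lane $0$ is reserved for reactions. Assign distinct lanes $1,\dots,P$ as follows: one \emph{standard lane} to each $v\in\V$, and one \emph{push lane} to each pair of a class and a colour. Assign a distinct integer $p_s>P$ to each station. We claim that $Y$ and $H_0$ can be chosen so that the following holds.
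\begin{enumerate}
\item[(L)] Let $v,\tilde v\in\V$ and $x\in\R^3$. Spheres centred on $x+\R v+\eps(0,z_\perp+H\Z^2)$ and on $x+\R\tilde v+\eps(0,\tilde z_\perp+H\Z^2)$ do not touch if $z_\perp$ and $\tilde z_\perp$ lie in different lanes among $0,\dots,P$.
\end{enumerate}
For each pair $v,\tilde v$ fix a nonzero $\xi\in\Z^2$ orthogonal to $v_\perp/v_1-\tilde v_\perp/\tilde v_1$. The linear function $y\mapsto\xi\cdot(y_\perp-y_1v_\perp/v_1)$ vanishes on $v$ and $\tilde v$. So a contact would imply
\[
\operatorname{dist}\big(\xi\cdot(z_\perp-\tilde z_\perp),H\Z\big)\le C .
\]
Take $Y$ with large positive components and with all the $|\xi\cdot Y|$ large. Then take $H_0$ much larger than $|Y|\max p_s$. The inequality is now impossible, which proves (L).

\medskip\noindent\emph{Step 3: reactions.} To perform $(\gamma,\lambda)$ at site $k$ and time $n$, shrink $\gamma$ by the factor $\eps$ and take its translates by
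\[
\big(n+\eps(\lambda_0+iM),\ k+\eps(0,\lambda_\perp+Hj)\big),
\]
with $i,j$ as in \eqref{block}. By \eqref{leg}, the translates of the leg with velocity $v$ form a block in lane $0$ with label $\lambda+\lambda^{\gamma,v}$.

We check that spheres in different translates do not touch. If they are on the same leg, they are at least $\eps\min(M,H)$ apart. Suppose they are on different legs of the same side, with velocities $v,\tilde v$. If $\xi\cdot(j-\tilde j)\ne0$, they are far apart because $H$ is large. If $\xi\cdot(j-\tilde j)=0$, then $(0,j-\tilde j)$ lies in the span of $v$ and $\tilde v$. The translation then does not change the distance between the paths, which exceeds $\eps$ by (ii). There remain legs on opposite sides, and the case in which one sphere is between collisions. A contact then forces $|x_1-k_1|\le C\eps$ for both spheres. Since $v_1\neq0$ on every leg, each sphere is within $C\eps$, in space and time, of the origin of its own translate. For large $M$ and $H$ the two translates coincide.

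\medskip\noindent\emph{Step 4: changing lane.} We now shift a given block, at the station $(v,e,s)$ and time $n+s$, by $-l\eps e$, where $l\in\mathbb N$. For each slice use $l$ auxiliary \emph{rows}, with centres
\[
X_i(t)+(t-n-s)e+\eps ye+\eps(\zeta+Hj')e',\qquad1\le j'\le N_2 .
\]
The rows lie near a trigger track. The $l$ values $y\in M\Z$ are distinct and independent of $i$ and $\eps$. No value is used in two different shifts.

Let $\zeta_0=(0,z_\perp)\cdot e'$. When $\zeta=\zeta_0$, the rows are aligned with the slice. By $(*)$ they cross it, displace it by $-l\eps e$, and are themselves advanced by $N_2\eps e$. They must be aligned only briefly, since the trigger track passes through other blocks. We start them with $\zeta\in\zeta_0+\Z$ within $1$ of $p_s(0,Y)\cdot e'$. Along each row we send $\zeta-\zeta_0$ further spheres, the \emph{keys}, with centres
\[
X_i(t)+(t-n-s)e+\eps ye+(t-n-s^-)e'-2\eps j''e',\qquad1\le j''\le\zeta-\zeta_0 .
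\]
By $(*)$ the keys align the row near time $n+s^-$. Near time $n+s^+$ a second train of keys, aimed at the advanced row, lowers $\zeta$ to within $1$ of $-p_s(0,Y)\cdot e'$. Before the first keys arrive and after the second keys pass, we call the row \emph{parked}. One shift uses $O(N_1N_2)=O(\eps^{-2})$ spheres. Two observations show that they have no other contacts.

First, take two rows of one station, neither crossing a slice, whose tracks differ by a multiple of $e'$, possibly zero. Modulo $e'$, their positions differ by $\eps(t'v+y'e)$, where $|t'|>1$ or $|y'|\ge M$ once $N_2$ is large. As $|v_1|\ge1$ and $M>|v|+1$, the lines carrying the two rows are more than $\eps$ apart. A key runs along the moving line that its own row occupies before, or after, the crossing. By (T1) and the same estimate, it touches no other row and no key of another row.

Second, consider a parked row and the linear function
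\[
\chi(x)=x\cdot e'-x_1\,(v\cdot e')/v_1 ,
\]
which vanishes on $v$ and $e$. It has one and the same constant value $\chi_0$ on the trigger track, on every track met in (T2), and on every line crossed in (T4). On the parked row, $\chi\in\chi_0+\eps(\zeta+H\Z)$. On a block on any of these tracks or lines, $\chi$ has the same form, with $\zeta$ replaced by the $e'$-coordinate of a point in one of the lanes $0,\dots,P$. The same is true of an aligned row. On a parked row of another station, $p_s$ is replaced by a different integer. By the choice of $Y$ and $H_0$, the values of $\chi$ differ by more than $C\eps$ in every case, so there is no contact.

By (T3), a row that is not parked meets only its target block, keys, and rows on its own track. Rows of different slices in the same shift lie in planes $x_1=\hbox{const}$ at least $M\eps$ apart. All remaining pairs are covered by the two observations. By (T3) again, no other block is near the target during the shift.

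\medskip\noindent\emph{Step 5: assembly.} A block normally travels in the standard lane $p$ of its velocity, with $z_\perp=pY+\lambda_\perp$. Two shifts change $z_\perp$ by any required integer vector. Before a reaction at time $n$, use the stations in $(n-1/G,n)$ to move the incoming blocks to the positions of Step 3. Use the stations in $(n,n+1/G)$ to return the outgoing blocks to their standard lanes. The labels ensure that these changes are integer vectors.

For a push, move the blocks during $(n,n+1/G)$ to $z_\perp=pY+\lambda_\perp$, where $p$ is the push lane of their class and colour. The two groups cannot meet before this is done. Their spheres now lie on $N_2^2$ common lines, each carrying $KhN_1$ spheres of either velocity. By $(*)$ they have crossed by time $n'-1$ and are displaced by $\pm KhN_1\eps e_1=\pm he_1$. So they are again on main tracks, and we return them to their standard lanes during $(n'-1/G,n')$.

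Whenever main tracks meet, the blocks present are in different lanes unless they belong to the same reaction or push, and (L) applies. In the middle of a push no shift is in progress. By (L), the pushed spheres avoid all standard lanes and other push lanes. The colouring keeps them away from other pushes in the same lane. By (T4) and Step 4 they avoid keys and parked rows. Hence the intended contacts are the only ones.
\end{proof}

\section{Steering the lattice gas}

Let $\V_0\subset\Q^3$ be a finite set containing $v^\pm=\pm e_1$. Put $\sigma_{v^\pm}=\pm1$, and $\sigma_v=0$ for other $v$.

\begin{prop}\label{steer}
Given $\V_0$ and $B\ge1$, there are $J_0,\phi_0>0$ with the following property. Let $T<\infty$. Let $f_v$, $v\in\V_0$, and $J$ be smooth functions on $[0,T]\times\R^3$ with bounded derivatives, with $B^{-1}\le f_v\le B$ and $0\le J\le J_0$. Suppose that
\begin{equation}\label{kin}
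S_v:=\partial_tf_v+v\cdot\nabla f_v+\sigma_v\partial_1J\quad\hbox{satisfies}\quad\sum_vS_v\,(1,v,|v|^2)=0 .
\end{equation}
Then $\sum_vf_v\,(1,v,\frac12|v|^2)$ is realizable at every density $\phi\le\phi_0$.
\end{prop}

\begin{proof}
\emph{Step 1: constants.} A Galilean transformation along $e_1$ preserves the form of \eqref{kin} and takes motions to motions. So we may assume $v_1>0$ on $\V_0$. By Proposition~\ref{span} there is a finite set $\Gamma$ of reactions, closed under reversal, whose $\nu_\gamma$ span all functions on $\V_0$ orthogonal to $1,v,|v|^2$. Let $\V$ consist of $\V_0$ and the leg velocities. After a change of the unit of time, $\V\subset\Z^3$, and Section 3 applies. With $c=c_+-c_-$, set
\begin{equation}\label{const}
\kappa=\frac1{8B},\quad\alpha_0=\frac{\kappa}{8BD^2},\quad\delta=\frac{\alpha_0c}{5K},\quad J_0=\frac{\delta D^2\alpha_0}{\kappa},\quad\phi_0=\frac{\kappa b^2}{KH_0^2}.
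\end{equation}
These depend only on $\V_0$ and $B$. The accuracy will be governed by further parameters $\eta,L,\tau,r$, chosen in that order.

\medskip\noindent\emph{Step 2: labelled densities.} For $v\in\V\setminus\V_0$ put $f_v=\eta$, a small positive constant, and $S_v=0$. Express $S$ linearly through the $\nu_\gamma$, and assign negative parts of coefficients to the reverse reactions. This gives $S=\sum_\gamma\omega_\gamma\nu_\gamma$ with bounded Lipschitz functions $\omega_\gamma(t,x)\ge0$.

Let $F$ be the set of labels with $|\lambda_0|\le L$, and define
\[
\alpha=\alpha_0(1+J/J_0)\in[\alpha_0,2\alpha_0],\qquad a=D^2\alpha/|F| .
\]
Let $L_0=\max|\lambda_0^{\gamma,v}|$. For $v\in\V$ and $|\lambda_0|\le L+L_0$, consider
\begin{equation}\label{lab}
(\partial_t+v\cdot\nabla)g_{v,\lambda}=\frac{\kappa}{|F|}\sum_{\gamma:\,\nu_\gamma(v)\neq0}\omega_\gamma\,\nu_\gamma(v)\,\mathbf 1_F(\lambda-\lambda^{\gamma,v})-\sigma_v\,\delta\,\partial_1a\,\mathbf 1_F(\lambda).
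\end{equation}
If $|\lambda_0|\le L-L_0$, then $g_{v,\lambda}=\kappa f_v/|F|$ is a solution, by \eqref{kin} and \eqref{const}. The number of other labels is bounded independently of $L$, and for them the right side is $O(1/|F|)$. For those labels solve \eqref{lab} with initial value $C/|F|$, where $C$ is large and independent of $L$. For large $L$ we obtain Lipschitz functions with
\begin{equation}\label{gb}
g_{v,\lambda}\ge\frac{\kappa f_v}{|F|},\qquad\sum_\lambda g_{v,\lambda}=\kappa f_v+O(1/L)\le\frac14 .
\end{equation}

\medskip\noindent\emph{Step 3: a random process.} Let one lattice unit of length and of time correspond to $r$ physical units. We first define a process on all of $\Z^3$. Initially the slots are independent, and $(k,v)$ holds the label $\lambda$ with probability $g_{v,\lambda}(0,rk)$. For each $t=0,\tau,2\tau,\dots$ with $t+\tau\le T$, perform the following cycle, using independent coins.

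For each $(\gamma,\lambda)\in\Gamma\times F$ in turn, let the particles fly for $d\ge1$ steps. Then, at each site $k$ where the reaction is possible, perform it with probability
\begin{equation}\label{p1}
\frac{\tau\kappa\,\omega_\gamma(t,rk)/|F|}{\mathbb P(\hbox{the reaction is possible at }k)} .
\end{equation}
After one more step of flight, choose an integer $h=\delta\tau/r+O(1)$. If $(k,v^\pm)$ holds a label $\lambda\in F$ and $(k\pm he_1,v^\pm)$ is empty, \emph{mark} the particle with probability
\begin{equation}\label{p2}
\frac{a(t,rk)}{\mathbb P\big((k,v^\pm)\hbox{ holds }\lambda\hbox{ and }(k\pm he_1,v^\pm)\hbox{ is empty}\big)} .
\end{equation}
Finally let all particles fly for $\lceil\tau/r\rceil$ steps, and displace the marked ones by $\pm he_1$. No two particles arrive in the same slot.

We choose $d$ and $h$ to make the relevant slots independent. Inductively, at each stage the slots at $k$ are functions of the initial variables and coins at the sites $k+\mathcal A$. Here $\mathcal A\subset\Z^3$ is deterministic, and its cardinality is bounded independently of $r$, because the number of stages is. Take the least $d\ge1$ with $d(v-\tilde v)\notin\mathcal A-\mathcal A$ for all $v\ne\tilde v$. After that flight, the slots at any one site are independent. Take $h$ nearest to $\delta\tau/r$ with $he_1\notin\mathcal A-\mathcal A$. The two slots in \eqref{p2} are then independent. Both $d$ and $h-\delta\tau/r$ stay bounded as $r\to0$, so a cycle lasts $\tau+O(r)$ physical units.

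Let $G_{v,\lambda}(k)$ be the probability that $(k,v)$ holds $\lambda$. As long as
\begin{equation}\label{Gb}
G_{v,\lambda}\ge\frac{\kappa\inf f_v}{2|F|},\qquad\sum_\lambda G_{v,\lambda}\le\frac12,
\end{equation}
the denominator in \eqref{p1} is bounded below in terms of $\eta$ and $L$. So \eqref{p1} is at most $1$ for small $\tau$. The denominator in \eqref{p2} is at least $\kappa/(4B|F|)=2D^2\alpha_0/|F|\ge a$, so \eqref{p2} is also at most $1$.

Each reaction stage changes the probabilities of its twelve labelled slots by exactly $\pm\tau\kappa\omega_\gamma(t,rk)/|F|$. For $\lambda\in F$, the displacement changes $G_{v^\pm,\lambda}$ by
\[
a(t,rk\mp rhe_1)-a(t,rk)=\mp\tau\delta\,\partial_1a(t,rk)+O(\tau^2)+O(r).
\]
Thus one cycle integrates \eqref{lab} along characteristics with error $O(\tau^2)+O(r)$. The right side of \eqref{lab} is prescribed, so the errors simply add. At every stage of the cycle starting at $t$,
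\begin{equation}\label{err}
|G_{v,\lambda}(k)-g_{v,\lambda}(t,rk)|\le C\tau+o(1)\qquad(r\to0),
\end{equation}
with $C$ independent of $\tau$. For small $\tau$ and $r$, \eqref{gb} and \eqref{err} maintain \eqref{Gb}. So the process is well defined.

Recall McDiarmid's inequality \cite{McD}. If $X$ is a function of $N$ independent variables, and changing one of them changes $X$ by at most $C$, then
\[
\mathbb P(|X-\mathbb EX|\ge y)\le2\exp\big(-2y^2/(NC^2)\big).
\]
Each of our variables affects a bounded number of slots. Fix a large physical cube $Q$ and finitely many test functions $\psi$. With probability tending to one as $r\to0$, the following hold in every cycle.
\begin{enumerate}
\item[(a)] At its start, $r^3\sum_k\psi(rk)\mathbf 1\{(k,v)\hbox{ occupied}\}$ is within $o(1)$ of its mean for each $v$ and $\psi$.
\item[(b)] On each lattice interval in $Q$ parallel to $e_1$, the number of marked particles of a given class and velocity $v^\pm$ is within $r^{-2/3}$ of its mean $\sum_k\alpha(t,rk)$.
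\end{enumerate}
For (b), there are polynomially many intervals in $1/r$, and each fails with probability at most $2\exp(-r^{-1/3}/C)$. Fix an outcome satisfying (a) and (b).

\medskip\noindent\emph{Step 4: a history.} Start with the particles of this outcome that lie in $Q$. Suppose that at the start of a cycle our history agrees with the process in a cube $Q'\subset Q$. Copy the reactions of the process, shrinking $Q'$ by $O(r)$ to retain agreement.

It remains to group the marked particles in $Q'$ into pushes. For each line, class and velocity $v^\pm$, divide them from left to right into groups of $Kh$. Put $\ell=c\tau/5$, so that $rKh=\alpha_0\ell+O(r)$. By (b), each complete group has physical length between $\ell/2$ and $\ell$, and the $i$th groups of the two velocities occupy the same interval, up to errors $o(1)$.

Pair the $i$th group of velocity $v^+$ with the $(i+2)$nd group of velocity $v^-$. They start in the correct order and span at most $3\ell+o(1)$. Their relative free displacement is $5\ell+o(1)$, so they cross in time. Colour the pair by $i$ modulo $20$. Two pairs of one colour start at least $17\ell/2-o(1)$ apart. They remain more than $3\ell$ apart, which exceeds $r(2h+2)$. Omit the pairs that come within $2\ell$ of the ends of the line in $Q'$. The others have their destinations in $Q'$, where the slots are empty. They are therefore admissible pushes.

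At the end of the cycle the history agrees with the process in a cube smaller by $C\tau$, with $C$ independent of $\tau$. If $Q$ is large, they agree near the supports of the test functions throughout all cycles. After the last cycle let the particles fly freely.

\medskip\noindent\emph{Step 5: hard spheres.} Apply Proposition~\ref{sim} with
\[
H=\Big(\frac{\kappa b^2}{K\phi}\Big)^{1/2}\ge H_0,
\]
and multiply lengths and times by $r$. As $N_1\to\infty$, the mass of a block tends to $r^3b^2/(KH^2\phi)=r^3/\kappa$. The mass, momentum and energy of the auxiliary spheres tend to zero. Every sufficiently small physical diameter is obtained by choosing $N_1$ suitably and replacing the factor $r$ by $r(1+o(1))$.

By (a), \eqref{gb} and \eqref{err}, at the start of each cycle the tested densities of the spheres differ from those of $\sum_{\V_0}f_v(1,v,\frac12|v|^2)$ by
\[
O(\eta)+O(1/L)+O(\tau)+o(1).
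\]
By Proposition~\ref{sim}, during one cycle the mass, momentum and energy of the blocks are conserved and are moved over distances $O(\tau)$. The same bound therefore holds at all times in $[0,T]$. We choose $\eta$, $1/L$, $\tau$, $r$ and the diameter successively small, and conclude by a diagonal argument.
\end{proof}

\section{Realization of weak solutions}

It remains to represent the fluxes by finitely many velocities. Let $\Xi(v)=(1,v,v\otimes v,\frac12|v|^2v)$, and let $\mathcal U$ be the open set of $(\rho,m,P,q)$ with $\rho>0$, $P$ symmetric and $P-m\otimes m/\rho>0$.

\begin{lemma}\label{mom}
For every compact $\mathcal K\subset\mathcal U$ there are $B\ge1$ and a finite set $\V_0\subset\Q^3$, containing $\pm e_1$, such that each point of $\mathcal K$ equals $\sum_{\V_0}f_v\,\Xi(v)$. The weights lie in $[B^{-1},B]$ and depend measurably on the point.
\end{lemma}

\begin{proof}
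We first show that each point of $\mathcal U$ is the integral of $\Xi$ against a positive measure with finite support. After translating the velocities we may assume $m=0$. Let $n_1,n_2,n_3$ be orthonormal eigenvectors of $P$, with eigenvalues $P_i>0$. Choose $x_i,y_i>0$ with
\[
x_iy_i=3P_i/\rho,\qquad x_i-y_i=2q\cdot n_i/P_i .
\]
Divide the mass $\rho/3$ between $x_in_i$ and $-y_in_i$ so that its mean is zero. The sum of these three measures has the required moments.

Thus the open set $\mathcal U$ lies in the closure of the convex cone generated by $\Xi(\Q^3)$, and hence in its interior. By compactness, $\mathcal K$ lies in the interior of the cone generated by $\Xi(\V_0)$ for a finite set $\V_0$, to which we add $\pm e_1$. For large $B$, the set $\mathcal K-B^{-1}\sum_{\V_0}\Xi(v)$ still lies in this cone. So there are weights $f_v\ge B^{-1}$. They are bounded because they sum to $\rho$, and the choice of least Euclidean norm is measurable.
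\end{proof}

\begin{proof}[Proof of Theorem~\ref{hp}]
Put $\beta=\tr\Pi-2E$ and $P=\Pi-\beta\,e_1\otimes e_1$, so that $\tr P=2E$. If $\beta_0\le1/(2A)$, then $(\rho,m,P,q)$ takes values in a compact subset of $\mathcal U$ that depends only on $A$. Take $\V_0$ and $B$ from Lemma~\ref{mom}, and then $J_0$ and $\phi_0$ from Proposition~\ref{steer}. Set $\beta_0=\min(1/(2A),2J_0)$.

Let $f_v(t,x)$ be the weights of $(\rho,m,P,q)$ and let $J=\beta/2$. The term $\sigma_v\partial_1J$ contributes nothing to the balance of mass or energy, and contributes $\partial_1\beta\,e_1$ to that of momentum. Hence \eqref{kin}, in the sense of distributions, is exactly \eqref{bal}.

Mollify $f_v$ and $J$ in $x$, and in $t$ with a kernel that uses only later times. This preserves \eqref{kin} and the bounds. By Proposition~\ref{steer}, on any interval $[0,T']$ with $T'<T$ the mollified densities are realizable at every density $\phi\le\phi_0$. Since the fluxes are bounded, $t\mapsto\int(\rho,m,E)\psi\,dx$ is Lipschitz. So the mollified densities converge in the sense of \eqref{conv}, and a diagonal argument completes the proof.
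\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $m=\rho u$, $\Pi=\rho u\otimes u+pI$ and $q=(E+p)u$. For small $\phi$, the first three conditions in \eqref{range} hold with a constant that depends only on $A$. Moreover
\[
0\le\tr\Pi-2E=3\rho\theta\,\big(Z(\phi\rho)-1\big)\le3CA^3\phi ,
\]
which is at most $\beta_0$ for small $\phi$. Theorem~\ref{hp} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{baro}]
Take $\phi_0$ and $\beta_0$ from Theorem~\ref{hp} for the constant $\max(A,2)$. For large $\Lambda$ define
\[
\tilde\rho=\rho,\qquad\tilde m=\frac m\Lambda,\qquad\tilde\Pi=I+\frac1{\Lambda^2}\Big(\frac{m\otimes m}\rho+p(\rho)I\Big),\qquad\tilde E=\frac32-\frac{\beta_0}4,\qquad\tilde q=0,
\]
with the right sides evaluated at $(t/\Lambda,x)$. These fields satisfy \eqref{bal}. Since $\tr\tilde\Pi-2\tilde E=\beta_0/2+O(\Lambda^{-2})$, they also satisfy \eqref{range} when $\Lambda$ is large. Let the motions $x_i(t)$ realize them. Then the curves $x_i(\Lambda t)$ are again motions, and they realize $(\rho,m,\Lambda^2\tilde E)$.
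\end{proof}

\end{document}
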